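\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\ra}{\rightarrow}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\numberwithin{equation}{section}

\begin{document}
\title{Rationality and stable rationality of universal Picard varieties of low genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushleft}\textbf{Abstract:}
Let $\Pic_{d,g}$ be the moduli space of curves of genus $g\geq3$ with a line bundle of degree $d$. It is known to be unirational exactly when $g\leq9$. We prove that $\Pic_{g,g}$ is stably rational in this whole range, which decides its stable rationality in every genus. For $g\leq6$ we prove that $\Pic_{d,g}$ is stably rational in every degree, with the possible exception of $d\equiv4\pmod 8$ in genus five, and that it is rational whenever it carries a Poincar\'e bundle.
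\end{flushleft}

\section{Introduction.}
Let $g\geq3$, and let $\Pic_{d,g}$ be the moduli space of pairs $(C,L)$, with $C$ a smooth complex projective curve of genus $g$ and $L$ a line bundle of degree $d$ on $C$. It is irreducible of dimension $4g-3$. Put
\[\chi=d-g+1,\qquad m=\gcd(\chi,2g-2).\]
A Poincar\'e bundle exists over a dense open subset of $\Pic_{d,g}$ if and only if $m=1$ (see \cite{MR}). The basic example is $\Pic_{g,g}$, which is birational to the universal symmetric product $\mathcal{M}_{g,g}/S_g$ and is called the universal Jacobian in \cite{FV}.

Verra \cite{Ve} proved that $\Pic_{d,g}$ is unirational for $g\leq9$. For $g\geq10$ its Kodaira dimension is non-negative (see \cite{FV} for $d=g$, and \cite{BFV,CKV} in general). We ask which of the unirational ones are rational or stably rational. Verra's parametrization has large degree and does not answer this. Neither do the rationality theorems for $\mathcal{M}_{g,n}$ in \cite{CF,BCF}, where the points are ordered.

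The closest result we know is that of Florence, Hoffmann and Reichstein \cite{FHR} on twisted forms of $\overline{\mathcal{M}}_{g,n}$. It implies that $\Pic_{d,g}$ is stably rational when $g\leq5$ and $m=1$. When $m>1$ the universal symmetric products are non-trivial Severi--Brauer fibrations over $\Pic_{d,g}$, so information on pointed curves is no longer enough.

Our results are the following.

\begin{thm}\label{one}
$\Pic_{g,g}$ is stably rational if and only if $g\leq9$.
\end{thm}

\begin{thm}\label{two}
$\Pic_{d,g}$ is stably rational in each of these cases:

$(1)$ $g=3$, $4$ or $6$, and $d$ is arbitrary;

$(2)$ $g=5$ and $d\not\equiv4\pmod8$;

$(3)$ $g=8$ and $m=1$.
\end{thm}

\begin{thm}\label{three}
$\Pic_{d,g}$ is rational in each of these cases:

$(1)$ $g\leq6$ and $m=1$;

$(2)$ $g\leq4$ and $d\not\equiv g-1\pmod{2g-2}$.
\end{thm}

\begin{rem}
We do not decide stable rationality for $\Pic_{4,5}$, for $g=8$ with $m>1$, or for $g=7,9$ with $\chi\not\equiv\pm1\pmod{2g-2}$. For all $g\leq9$ and $m=1$ we do prove that $CH_0$ is universally trivial (Corollary \ref{chow}). For $\Pic_{2,3}$, whose rationality is a hypothesis of Theorem 1.3 in \cite{IM}, we obtain only stable rationality.
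\end{rem}

The method is to place the curve in a fixed rational variety and to describe the pair $(C,L)$ by linear data. When $\chi=1$ we choose general points first and then a curve through them. In most other cases we view $L$ as a sheaf of dimension one and write it as the cokernel of a general map of vector bundles. For plane curves, without dividing by $PGL_3$, this is Van den Bergh's link between Picard varieties and matrix invariants \cite{VdB}. We then simplify the group that acts, in the manner of Katsylo \cite{Ka} and Schofield \cite{Sc}.

Sections 3 and 4 contain these two tools. Sections 5, 6 and 7 treat $g\leq6$ and end with the proof of Theorem \ref{three}. Theorems \ref{one} and \ref{two} are completed in Section 8.

\section{Notations.}
Write $P(g,\chi)$ for $\Pic_{\chi+g-1,g}$. The maps $L\mapsto L\otimes\omega_C$ and $L\mapsto\omega_C\otimes L^{-1}$ show that it depends only on $\pm\chi$ modulo $2g-2$. We often use that a general curve of genus $g\geq3$ has no automorphisms.

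We write $X\approx Y$ for birational varieties, and $X/G$ for a model of $\C(X)^G$. Let $N_n=T\rtimes S_n$ be the normalizer of the diagonal torus $T$ in $PGL_n$. It has a dense orbit in $\p^{n-1}$, with stabilizer $S_n$. We collect four standard facts; see \cite{CTS} for the invariant theory.

$(\mathbf{F}_1)$ Let a linear algebraic group $G$ act generically freely on $X$, and put $F=\C(X)^G$. The generic fiber of $X\dashrightarrow X/G$ is a $G$-torsor over $F$. For an equivariant fibration $Y\ra X$, we call the generic fiber of $Y/G\dashrightarrow X/G$ the \emph{twist} of $Y$. The twist of an equivariant vector bundle is a vector space (the no-name lemma). In particular $R/S_n$ is rational for every representation $R$ containing the standard one.

$(\mathbf{F}_2)$ Suppose moreover that $G=H/Z$ with $Z$ a central torus. An $H$-equivariant bundle $W$ on $X$ has \emph{weight} $w$ if $Z$ acts on its fibers by the character $w$. We write characters additively. There is a homomorphism $w\mapsto\alpha_w\in\mathrm{Br}(F)$ such that the index of $\alpha_w$ divides the rank of every bundle of weight $w$. The twist of $\Gr(n,W)$ is a generalized Severi--Brauer variety, and it is $F$-rational if this index divides $n$ (see \cite{Bl}). If $\alpha_w=0$, for example if two bundles of weight $w$ have coprime ranks, then the twist of $\p(W)$ is a projective space.

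$(\mathbf{F}_3)$ Denote by $BG$ the stable birational class of $R/G$, for $R$ a generically free representation. If $G$ acts generically freely on a vector bundle over an invariant open subset of any representation, then the quotient has class $BG$. The class $BG$ does not change when $G$ is replaced by a Levi subgroup. We have $BN_n=BPGL_n$, and this class is stably rational for $n\leq6$. This is classical for $n=2$; see \cite{Fo} for $n=3,4$, \cite{BL} for $n=5$, and \cite{Ka,Sc} for $n=6$. The quotient of pairs of $3\times3$ matrices by conjugation is rational \cite{Fo}.

$(\mathbf{F}_4)$ Over any field of characteristic zero, symmetric powers of a rational variety are rational \cite{Ma}, and del Pezzo surfaces of degree five are rational (see \cite{Sk}).

\section{Adding and removing general linear groups.}
Let $H$ be a linear algebraic group and $Z$ a normal torus in $H$. Let $H$ act transitively on a finite set $I$, and let $(w_i)_{i\in I}$ be characters of $Z$ which $H$ permutes accordingly. Form
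\[H'=GL_n^I\rtimes H,\]
and embed $Z$ in $H'$ as a normal subgroup by $z\mapsto((w_i(z))_i,z)$. We say that $H'$ is obtained from $H$ by \emph{adding} $GL_n^I$ with weights $w_i$, and $H$ from $H'$ by \emph{removing} it.

\begin{lemma}\label{move}
Fix $i\in I$, with stabilizer $H_i$. Suppose that $H_i$ has representations of weight $w_i$ such that the greatest common divisor of their dimensions divides $n$. Then $B(H'/Z)=B(H/Z)$.
\end{lemma}
\begin{proof}
Let $R$ be a generically free representation of $H/Z$, and put $F=\C(R)^H$ and $F'=\C(R)^{H_i}$. Let $W_i$ be a representation of $H_i$ of weight $w_i$ and dimension larger than $n$, and let $\bigoplus_{j\in I}W_j$ be the induced representation. Then
\[R\oplus\bigoplus_{j\in I}\Hom(\C^n,W_j)\]
is a generically free representation of $H'/Z$. The generic fiber of its quotient over $R/H$ is birational to the Weil restriction from $F'$ to $F$ of the twist of $\Gr(n,W_i)$. By $(\mathbf{F}_2)$, applied to $H_i/\ker w_i$, this twist is $F'$-rational. Hence its Weil restriction is $F$-rational.
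\end{proof}

Every addition or removal below is an application of this lemma. After a removal the remaining weights will always generate the character group of $Z$, so that $Z$ still embeds in the remaining group.

\section{Line bundles as cokernels on rational surfaces.}
For $g=3,4,6$ let $S$ be $\p^2$, $\p^1\times\p^1$, or the quintic del Pezzo surface respectively. Let $K$ be its canonical divisor. Take the linear system $|\mo(4)|$, $|\mo(3,3)|$ or $|-2K|$. A general curve of genus $g$ belongs to this system, and an isomorphism between general members extends uniquely to $S$ (see \cite{SB} for $g=6$). Therefore
\[P(g,\chi)\approx M_\chi/\Aut(S),\]
where $M_\chi$ is the irreducible variety of line bundles of Euler characteristic $\chi$ on smooth members. Its dimension is $17$, $19$ or $21$. Let $\hat G$ be $GL_3$, $GL_2^2\rtimes S_2$ or $S_5$; it maps onto $\Aut(S)$.

\begin{lemma}\label{pres}
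Let $A,B$ be $\hat G$-equivariant vector bundles of the same rank with $\Hom(B,A)=\Ext^1(B,A)=0$. Suppose that $c_1(B)-c_1(A)$ is the class of the linear system and that $\chi(B)-\chi(A)=\chi$. Put $H=(\Aut A\times\Aut B)\rtimes\hat G$.

$(1)$ If a general $L\in M_\chi$ is the cokernel of a map $A\ra B$, then $P(g,\chi)\approx\Hom(A,B)/H$, and the generic stabilizer is the kernel $Z$ of the action.

$(2)$ The hypothesis of $(1)$ holds if $A^\vee\otimes B$ is globally generated and
\begin{equation}\label{count}
\dim\Hom(A,B)-\dim\Aut A-\dim\Aut B+1\geq\dim M_\chi.
\end{equation}
In this case (\ref{count}) is an equality.
\end{lemma}
\begin{proof}
The maps whose determinant defines a smooth curve form an open set, and their cokernels lie in $M_\chi$. By the two vanishings, a homomorphism between two such cokernels lifts uniquely to the resolutions. So the fibers of the map to $M_\chi$ are the orbits of $\Aut A\times\Aut B$, and the stabilizers consist of scalars.

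An element of $H$ fixing a general map induces an automorphism of the curve, hence acts trivially on $S$, hence acts on $A$ and $B$ by one scalar. This proves (1). In (2) the open set is non-empty by Bertini's theorem for degeneracy loci, and we conclude by comparing dimensions.
\end{proof}

We recall some bundles on the quintic del Pezzo surface from \cite{KN}. Let $F_1,\dots,F_5$ be the classes of conics, so that $\sum F_i=-2K$. The embedding $S\subset\Gr(2,5)$ gives a sequence $0\ra U\ra\mo^5\ra Q\ra0$ with $\det U=\omega_S$. For each $i$ there is an exact sequence
\begin{equation}\label{useq}
0\ra\mo(F_i)\ra U^\vee\ra\mo(-K-F_i)\ra0.
\end{equation}
The collection $U,\mo(-F_1),\dots,\mo(-F_5),\mo$ is full, strong and exceptional. The $\mo(-F_i)$ are mutually orthogonal, and $\Hom(U,\mo(-F_i))=\C$. The pair $(\mo,Q)$ is a mutation of $(U,\mo)$, so it is exceptional too.

The bundle $U$ is $S_5$-invariant. It is linearizable, because the obstruction is killed by its rank $2$ and by $h^0(U^\vee)=5$. Similarly $\mo(F_i)$ is linearizable for its stabilizer, because $h^0(F_i)=2$ and $h^0(-K-F_i)=3$. Hence $Q$ and $\mathcal{F}:=\bigoplus_i\mo(-F_i)$ are equivariant.

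\begin{prop}\label{table}
The conclusion of Lemma \ref{pres} $(1)$ holds in the following cases.
\[\begin{array}{c|c|c|c}
(g,\chi)&A&B&\text{left side of (\ref{count})}\\ \hline
(3,2)&\mo(-2)^2&\mo^2&24-4-4+1\\
(3,4)&\mo(-1)^4&\mo^4&48-16-16+1\\
(4,2)&\mo(-1,-2)\oplus\mo(-2,-1)&\mo^2&24-2-4+1\\
(4,3)&\mo(-1,-1)^3&\mo^3&36-9-9+1\\
(4,6)&\mo(-1,0)^3\oplus\mo(0,-1)^3&\mo^6&72-18-36+1\\
(6,3)&Q\otimes\omega_S&\mo^3&30-1-9+1\\
(6,4)&U^2&\mo^4&40-4-16+1\\
(6,5)&\mathcal{F}&\mo^5&50-5-25+1\\
(6,0)&U^{10}&\mathcal{F}^4&200-100-80+1\\
(6,-2)&\omega_S^{\oplus2}\oplus U^4&\mathcal{F}^2&100-60-20+1
\end{array}\]
\end{prop}
\begin{proof}
In the first eight rows $A$ has no cohomology and $A^\vee$ is globally generated, so Lemma \ref{pres} (2) applies. For the row $(6,3)$, note that $A$ is simple, $A^\vee=\Lambda^2Q$ and $h^2(A^\vee)=0$. By (\ref{useq}) we have $h^0(A^\vee)\geq\chi(A^\vee)=5\cdot6-20=10$, and the lemma forces equality.

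In the last two rows $\Ext^*(B,A)=0$, and we construct the resolution directly. Let $e\in\{0,2\}$ and let $L\in M_{-e}$ be general. Then $H^0(L)=0$, and $\Ext^1(L,\omega_S)=H^1(L)^\vee$ has dimension $e$. The middle term of the universal extension
\[0\ra\omega_S^{\oplus e}\ra E\ra L\ra0\]
has no cohomology. So it lies in the subcategory generated by the tilting bundle $\mathcal{T}=U\oplus\mathcal{F}$. This is the derived category of the path algebra of a star with five arms. The algebra is hereditary, and its indecomposable projective modules are $U$, which is simple, and the $\mo(-F_i)$, which have radical $U$.

We have $\Ext^*(\mathcal{T},E)=H^*(\mathcal{T}^\vee\otimes L)$. By (\ref{useq}), $\mathcal{T}^\vee\otimes L$ is filtered by general line bundles of Euler characteristic $4-e$ or $6-e$, so it has no $H^1$. Hence $E$ is a module, and its minimal projective resolution has the form
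\[0\ra U^a\ra\mathcal{F}^{4-e}\oplus U^k\ra E\ra0,\]
where $U^k$ splits off from $E$.

If $k>0$, then $e=2$ and $E=U\oplus E'$, with $E'$ a torsion sheaf and $c_1(E')=-K$. But $E'$ embeds in $L$, whose non-zero subsheaves have $c_1=-2K$. Thus $k=0$, and ranks give $a=10-3e$. The kernel of $\mathcal{F}^{4-e}\ra L$ is an extension of $\omega_S^{\oplus e}$ by $U^a$. It splits since $\Ext^1(\omega_S,U)=H^1(U^\vee)=0$.
\end{proof}

\section{Genus three and genus four cases.}
A general line bundle with $\chi=1$ has a unique effective divisor. This divisor consists of $g$ points which span the canonical space. In this section and the next we move them to the coordinate points.

\begin{prop}\label{gthree}
$P(3,1)$ and $P(3,2)$ are rational, and $P(3,0)$ has class $BPGL_4$.
\end{prop}
\begin{proof}
\emph{Case $\chi=1$.} We have $P(3,1)\approx\p(W)/N_3$, where $W$ is spanned by the quartic monomials other than $x^4,y^4,z^4$. Project to $\p\langle x^2yz,xy^2z,xyz^2\rangle$, where $N_3$ has a dense orbit with stabilizer $S_3$. The fiber is the permutation representation on the other nine monomials, and its quotient is rational.

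\emph{Case $\chi=2$.} The entries of a general map $\mo(-2)^2\ra\mo^2$ span a $4$-dimensional space $W$ of conics. Modulo $GL_2^2$, the map amounts to $W$, a smooth quadric $[q]\in\p(S^2W)$, and one of its two rulings.

A general $W$ is spanned by the squares of four linear forms with sum zero, which correspond to the base points of the orthogonal pencil. So $PGL_3$ has a dense orbit on the spaces $W$, with stabilizer $S_4$, and $W=\C\oplus V$ with $V$ standard. Hence
\[P(3,2)\approx\{(q,y)\in S^2W\oplus\Lambda^4W:\ y^2=\det q\}/(\C^*\times S_4),\]
where $\C^*$ has weights $1$ and $2$. (This is a double cover of the quotient used by Catanese for $\mathcal{R}_4$ in \cite{Ca}.)

Write $q=(a,v,q')\in\C\oplus V\oplus S^2V$. The equation has degree one in $a$, so we eliminate $a$. We then use $\C^*$ to set the invariant linear form on $S^2V$ equal to $1$. What remains is a representation of $S_4$ containing $V$, and its quotient is rational.

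\emph{Case $\chi=4$.} Here $H=GL_4\times GL_4\times GL_3$ acts on $\C^4\otimes\C^4\otimes\C^3$. The weights $a,b,c$ of $Z$ on the three factors satisfy the single relation $a+b+c=0$. There are representations of weight $c$ of dimensions $3$ and $16$, so we add $GL_1$ with weight $c$. Now we can remove $GL_3$, and then the second $GL_4$, whose weight is $-a-c$. We are left with $(GL_4\times GL_1)/Z=PGL_4$.
\end{proof}

\begin{prop}\label{gfour}
$P(4,\chi)$ is rational for $\chi=1,2,3$, and $P(4,0)$ has class $BPGL_6$.
\end{prop}
\begin{proof}
\emph{Case $\chi=1$.} The curve is cut out by a quadric $q=\sum_{i<j}q_{ij}x_ix_j$ and a cubic without terms $x_i^3$, the latter taken modulo multiples of $q$. Send a linear form $\ell$ to the four coefficients of the $x_ix_jx_k$ in $q\ell$. The matrix of this map is a general symmetric matrix with zero diagonal, so it is invertible. Thus the cubic has a unique representative in $X=\p\langle x_i^2x_j:i\neq j\rangle$, and
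\[P(4,1)\approx(X\times\p^5)/N_4.\]

The group $N_4$ acts generically freely on $X$. Indeed $T$ does, and the rational character space of $X/T$ contains the standard representation of $S_4$. The Brauer class of weight one is killed by $4$, and also by $3$ because of $\mo_X(-1)$. So it vanishes, and
\[P(4,1)\approx X/N_4\times\p^5\approx(X\times\p^3)/N_4\times\p^2\approx X/S_4\times\p^2.\]
The complement of the $S_4$-invariant hyperplane in $X$ is a representation containing the standard one. Hence $X/S_4$ is rational.

\emph{Case $\chi=2$.} With $V,V',W$ of dimension two, Proposition \ref{table} gives
\[P(4,2)\approx\big(\p(W\otimes V\otimes S^2V')\times\p(W\otimes V'\otimes S^2V)\big)/(PGL_2^3\rtimes S_2).\]
A general point of the first factor spans a hyperplane in $W\otimes V$. The equation of this hyperplane identifies $\p(V)$ with $\p(W)$. The second factor identifies $\p(V')$ with $\p(W)$ in the same way.

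The group acts transitively on such pairs of identifications, with stabilizer $SO_3\times S_2$. The fiber is $\p(S^2W\otimes S^2W)^2=\p(\Mat_3)^2$, where $SO_3$ acts by conjugation and $S_2$ exchanges the factors. Normalize both traces and pass to sum and difference. With $R$ the space of traceless matrices we get
\[P(4,2)\approx(R\oplus R)/(SO_3\times S_2),\]
where $S_2$ now acts by $-1$ on the second summand only.

The action of $SO_3$ on $R$ is generically free, so this is birational to $R/SO_3\times\C^8/\pm1$. The second factor is toric. Diagonalizing the symmetric part gives $R/SO_3\approx(\C^2\oplus\C^3)/S_4$, with $S_4$ acting on $\C^3$ as the rotation group of the cube. This is birational to $\p^2/S_4\times\p^3$, which is rational.

\emph{Case $\chi=3$.} Put $G=PGL_3^2$, acting on $\p(\Mat_3)$ by left and right multiplication. By Proposition \ref{table}, $P(4,3)$ is birational to the quotient by $G$ of the variety of pairs formed by $\Lambda\in\Gr(4,\Mat_3)$ and a quadric in $\p(\Lambda)$.

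The group $G$ acts generically freely on $\Gr(4,9)$ and on $\Fl(1,2,3;9)$. Indeed, a general cubic surface has no automorphisms, and neither has a plane cubic together with a general flag in the plane. Moreover the cokernel of a determinantal representation of either is simple. The tautological bundle on $\Gr(4,9)$ has the same weight as $\Mat_3$, and $4$ is prime to $9$. So $(\mathbf{F}_2)$ gives
\[P(4,3)\approx\Gr(4,9)/G\times\p^9\approx\Fl(1,2,3,4;9)/G\times\p^3\approx\Fl(1,2,3;9)/G\times\p^8.\]
Now $\p(\Mat_3^{\oplus3})/G$ is generically a torsor over $\Fl(1,2,3;9)/G$ under a Borel subgroup of $PGL_3$. Hence it is birational to $\Fl(1,2,3;9)/G\times\p^5$. It is also the quotient of pairs of $3\times3$ matrices by conjugation, so it is rational.

\emph{Case $\chi=6$.} Here $H=((GL_3\times GL_2)^2\rtimes S_2)\times GL_6$ acts on $\Hom(\C^3\otimes\C^2,\C^6)^{\oplus2}$. Let $u_i,v_i,w$ be the weights of $Z$ on the factors $GL_3,GL_2,GL_6$. The relations are $u_i+v_i=w$ for $i=1,2$.

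Using determinants we add $GL_1^2$ with weights $t_i=-3u_i-2v_i=v_i-3w$. The group $GL_6$ has representations of weight $3w$ of dimensions $20$, $56$ and $70$. Since $v_i=t_i+3w$, we can remove $GL_2^2$. It also has representations of weight $-2w$ of dimensions $15$ and $21$. Since $u_i=-t_i-2w$, we can remove $GL_3^2$. As $w,t_1,t_2$ form a basis of the character group of $Z$, the remaining quotient is $PGL_6\times S_2$.
\end{proof}

\section{Genus five case.}
We need one lemma on central simple algebras. Write $SB_k(\mathcal{A})$ for the form of $\Gr(k,n)$ attached to an algebra $\mathcal{A}$ of degree $n$.

\begin{lemma}\label{sb}
Let $\mathcal{A},\mathcal{A}'$ be central simple algebras of degree $5$ over a field $F\supset\C$, with $[\mathcal{A}']=\pm2[\mathcal{A}]$. Then $SB_2(\mathcal{A}')\approx\p^2\times SB_1(\mathcal{A})$ over $F$.
\end{lemma}
\begin{proof}
The group $N_5$ acts generically freely on $\Gr(2,5)$, and $\Gr(2,5)/T$ is the quintic del Pezzo surface $S$ (see \cite{Sk}). The tautological bundle and $\C^5$ have coprime ranks, so the twist of $\p^4$ has a dense set of rational points. That is, there is an equivariant rational map from $\Gr(2,5)$ to the open $T$-orbit in $\p^4$. It yields an $N_5$-equivariant birational map $\Gr(2,5)\dashrightarrow S\times\p^4$.

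The algebra $\mathcal{A}'$ has a maximal \'etale subalgebra, so it comes from an $N_5$-torsor. Twisting by this torsor and using $(\mathbf{F}_4)$, we get $SB_2(\mathcal{A}')\approx\p^2\times SB_1(\mathcal{A}')$.

Tregub \cite{Tr} proved that two algebras of the same degree which generate the same subgroup of $\mathrm{Br}(F)$, of order $e$, have birational Severi--Brauer varieties if $-1$ and $2$ generate $(\mathbb{Z}/e)^*$. Hence $SB_1(\mathcal{A}')\approx SB_1(\mathcal{A})$.
\end{proof}

\begin{prop}\label{gfiveodd}
$P(5,1)$ and $P(5,3)$ are rational.
\end{prop}
\begin{proof}
\emph{Case $\chi=1$.} The canonical curve is cut out by a net of quadrics, so $P(5,1)\approx\Gr(3,W)/N_5$ with $W=\langle x_ix_j:i<j\rangle$. As in \cite{FP}, we record the tangent lines at the five coordinate points. Let $X=(\p^3)^5$ parametrize a direction $t_i=(t_{ij})_{j\neq i}$ at each of them. Let $W_t\subset W$ be defined by the five conditions $\sum_jt_{ij}q_{ij}=0$.

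Fix $i$. For general $t$, the four conditions with index different from $i$ are already independent on the six coefficients $q_{jk}$ with $j,k\neq i$. To see this, specialize these four directions to the edges of a $4$-cycle. Hence $\dim W_t=5$, and the differentials of the quadrics in $W_t$ at the $i$-th point fill $t_i^\perp$. So a general net in $W_t$ determines $t$. Both $\Gr(3,W)$ and the bundle of the $\Gr(3,W_t)$ over $X$ have dimension $21$, hence they are equivariantly birational.

The torus $T$ acts generically freely on $X$. The rational character space of $X/T$ is the sum of irreducible representations of $S_5$ of dimensions $5$ and $6$. So $N_5$ acts generically freely on $X$. The bundle $W_t$ has weight $\pm2$, and $\Gr(3,W_t)=\Gr(2,W_t^\vee)$. Lemma \ref{sb} now gives
\[P(5,1)\approx\p^2\times(X\times\p^4)/N_5\approx\p^2\times X/S_5.\]
An invariant affine chart of $X$ is the representation of $S_5$ induced from the standard representation of $S_4$. It contains the standard representation of $S_5$, so $X/S_5$ is rational.

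\emph{Case $\chi=3$.} By \cite{AC}, ten general points of $\p^2$ are the nodes of an irreducible nodal septic. Septics with ten nodes vary in dimension $25$, so these curves form an open set in a $\p^5$-bundle over an open subset of $\Sym^{10}\p^2$. Its quotient by $PGL_3$ has dimension $17$, and it parametrizes curves of genus five with a net of degree seven.

Incomplete nets lie in some $|\omega_C(-x)|$, so they depend on at most $12+1+3=16$ parameters. Hence the general net is complete, and the quotient is birational to $P(5,3)$.

The group $PGL_3$ acts generically freely on $\Sym^{10}\p^2$. The generic torsor is trivial, since the twist of $\p^2$ has a zero-cycle of degree $10$. Let $J\subset PGL_3$ be the group of maps $(x,y)\mapsto(x+a,y+bx+c)$. Then $PGL_3/J$ is rational of dimension $5$, so
\[P(5,3)\approx(\Sym^{10}\p^2)/PGL_3\times\p^5\approx(\Sym^{10}\C^2)/J.\]
A general $J$-orbit meets the locus $\sum x_i=\sum y_i=\sum x_iy_i=0$ exactly once. This locus is generically a vector bundle over $\{\sum x_i=0\}/S_{10}$, so it is rational.
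\end{proof}

\begin{prop}\label{gfiveeven}
$P(5,4)$ has class $BPGL_4$, and $P(5,2)$ has class $BPGL_2$.
\end{prop}
\begin{proof}
\emph{Case $\chi=4$.} The bundle $\Omega_{\p^3}(2)$ is generated by its space of sections $\Lambda^2\C^4$. So a general map gives an exact sequence
\[0\ra T_{\p^3}(-2)^{2}\ra\mo^7\ra\mathcal{I}_C(4)\ra0,\]
with $C$ a smooth curve. From it we read off $H^1(\mathcal{I}_C)=H^0(\mathcal{I}_C(1))=H^1(\mathcal{I}_C(1))=0$, as well as $\chi(\mo_C(3))=20$ and $\chi(\mo_C(4))=28$. Thus $C$ is connected, of degree $8$ and genus $5$, and is embedded by a complete linear system.

Since $\C^7=H^0(\mathcal{I}_C(4))$, the curve determines the sequence. Hence the fibers of the map to $P(5,4)$ are the orbits of $H=GL_7\times GL_2\times GL_4$ on $\C^7\otimes\C^2\otimes\Lambda^2\C^4$. The kernel $Z$ of this action has weights $a,b,c$ with $a+b+2c=0$, and stabilizers in $H/Z$ embed in $\Aut C$. The quotient has dimension $84-67=17$. So it is birational to $P(5,4)$, and $H/Z$ acts generically freely.

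There are representations of weight $a$ of dimensions $7$ and $12$. We add $GL_1$ with weight $a$ and remove $GL_7$. The group $GL_4$ has representations of weight $-2c$ of dimensions $6$ and $10$, so we can remove $GL_2$. This leaves $PGL_4$.

\emph{Case $\chi=2$.} Let $P'$ parametrize triples $(C,L,p)$, with $p$ a point of the canonical $\p^4$. Then $P'\approx P(5,2)\times\p^4$. For a general triple, the quadrics through $C$ and $p$ cut out a smooth quartic del Pezzo surface $S$, with $C\in|-2K_S|$ and $p$ general on $S$. Its blow-up $\sigma:Y\ra S$ at $p$ is a smooth cubic surface with a distinguished line $e$.

The line bundle $L$ is generated by its two sections. The kernel $N$ of $H^0(L)\otimes\mo_S\ra L$ is a bundle of rank two without cohomology. Put $E=\sigma^*N^\vee(-e)$. Then
\[\det E=\mo_Y(2),\qquad E|_e=\mo_e(1)^2,\qquad E(-1)=\sigma^*(N^\vee\otimes\omega_S).\]
So $E(-1)$ has no cohomology, and neither has its Serre dual $E(-2)$. By Theorem B of \cite{Be}, $E$ is then the cokernel of a skew-symmetric matrix of linear forms
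\[M:V\ra\Lambda^2W^\vee,\qquad \p(V)=\p^3,\quad W^\vee=H^0(E)\simeq\C^6.\]
The matrix $M$ is determined by the isomorphism $\det E\simeq\mo_Y(2)$, hence by $E$ up to a scalar. The sequence
\[0\ra H^0(L)^\vee\otimes\mo_S\ra N^\vee\ra\omega_C^2\otimes L^{-1}\ra0\]
shows that $E(e)$ has no higher cohomology, and it gives a $2$-dimensional subspace of $H^0(E(e))\simeq\C^8$.

As in \cite{BD}, the line $e$ determines an isotropic subspace of $W$. The image of $M|_e$ is a quotient of $\mo_e(-1)^6$, so it has no $H^1$, and $W^\vee\ra H^0(E|_e)$ is onto. Thus the kernels of $M$ along $e$ span a subspace $W'$ of dimension $4$. Write $M|_e=sM_0+tM_1$. The kernel vectors are $sk_0+tk_1$, with
\[M_0k_0=M_1k_1=0,\qquad M_0k_1=-M_1k_0.\]
These equations show that $W'$ is isotropic for $M_0$ and $M_1$. It is the only such subspace of dimension $4$, since any of them contains all the kernels.

Now fix $e\subset\p(V)$ and $W'\subset W$. Let $R$ be the vector space of all $M$ for which $W'$ is isotropic along $e$. The Pfaffian of such an $M$ vanishes on $e$. Over a dense invariant open subset of $R$ the Pfaffian surface is smooth, and the spaces $\Hom(\C^2,H^0(E_M(e)))$, where $E_M=\operatorname{coker}M$, form a vector bundle $X$. On it acts
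\[H=\mathrm{Stab}(W')\times\mathrm{Stab}(e)\times GL_2.\]

We have attached an $H$-orbit in $X$ to a general triple. Conversely, a general point of $X$ gives a map $E_M(e)^\vee\ra\mo_Y^2$. Its cokernel is a line bundle on a smooth curve disjoint from $e$, because this is an open condition and $X$ is irreducible. Contracting $e$ recovers a triple, and the two constructions are inverse to each other. Hence $P'\approx X/H$.

An element fixing a general point acts trivially on $C$, so also on $\p^3$. It acts by a scalar on $L$, so also on $E$. The generic stabilizer is therefore the torus $Z=\C^*$ acting with weight $1$ on $W^\vee$ and $\C^2$, and with weight $2$ on $V$. A Levi subgroup of $H$ has factors $GL_4,GL_2,GL_2$ of weight $1$ and $GL_2,GL_2$ of weight $2$. We keep one $GL_2$ of weight $1$ and remove the others, using its standard representation and its determinant. This leaves $PGL_2$.
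\end{proof}

\section{Genus six case.}
\begin{prop}\label{gsix}
$P(6,1)$ and $P(6,3)$ are rational. $P(6,2)$ and $P(6,4)$ have class $BPGL_2$, $P(6,5)$ has class $BPGL_5$, and $P(6,0)$ has class $B(PGL_2\times PGL_5)$.
\end{prop}
\begin{proof}
\emph{Cases $\chi=1,3$.} Suppose that $S_5$ acts faithfully on $X$, and that all twists of $X$ by $S_5$-torsors are rational. Then
\[X/S_5\times\p^5\approx(X\times\C^5)/S_5\]
is rational, as one sees by projecting to $\C^5/S_5$. It is thus enough to show that $M_\chi$ is equivariantly birational to a vector bundle, or to the projectivization of one, with fibers of dimension at least $5$ over such an $X$.

The variety $M_1$ is birational to the bundle over $X=\Sym^6S$ whose fiber is the $\p^9$ of curves in $|-2K|$ through six given points. The twists of $X$ are rational by $(\mathbf{F}_4)$.

By Proposition \ref{table}, $M_3\approx\Gr(3,W)$ with $W=H^0(\Lambda^2Q)$ of dimension $10$. The action of $S_5$ is faithful, so $W$ has an irreducible summand $W'$ of dimension $4$, $5$ or $6$. Projection makes an open subset of $\Gr(3,W)$ a vector bundle of rank at least $12$ over $X=\Gr(3,W')$. The twists of $X$ are Grassmannians.

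\emph{Cases $\chi=-2,4,5$.} Now $Z=\C^*$, and it has weight $1$ on every general linear factor. By Proposition \ref{table}, Levi subgroups of $H$ are respectively
\[GL_2\times GL_4\times(GL_2^5\rtimes S_5),\quad GL_2\times GL_4\times S_5,\quad GL_5\times(GL_1^5\rtimes S_5).\]
In the first two we remove all general linear factors except the first $GL_2$, and we get $PGL_2\times S_5$. In the third we remove $GL_5$ and get $N_5$.

\emph{Case $\chi=0$.} Here $H=GL_{10}\times(GL_4^5\rtimes S_5)$, and $Z=\C^*$ has the same weight $w$ on all factors. Multiply both $H$ and $Z$ by a new factor $GL_1$, with character $t$. This does not change $H/Z$. Put
\[a=5w+t,\qquad b=-4w-t,\qquad\text{so that}\qquad w=a+b,\qquad t=-4a-5b.\]
The representations $S^5\C^{10}$ and $(\C^{10})^{\otimes5}$ have dimensions $2002$ and $10^5$, so we add $GL_2$ with weight $a$. Using the determinants of the factors $GL_4$, we add $GL_1^5$ with weight $b$.

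Now $\C^2\otimes\C^5$ has weight $w$, so we remove $GL_{10}$. The stabilizer of an index has a $2$-dimensional representation of weight $w$, so we remove $GL_4^5$. Finally we remove the factor $GL_1$ of weight $t$, using determinants. What remains is $PGL_2\times N_5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
We may assume $0\leq\chi\leq g-1$. In (1) we have $\chi=1$, or $\chi=3$ and $g\in\{5,6\}$. In (2) we have $g\leq4$ and $\chi\neq0$. These cases are covered by Propositions \ref{gthree}, \ref{gfour}, \ref{gfiveodd} and \ref{gsix}.
\end{proof}

\section{Genus seven, eight and nine cases.}
For $g=7,8,9$ let $(V,G)$ be respectively
\[(OG^+(5,10),PSO_{10}),\qquad(\Gr(2,6),PGL_6),\qquad(LG(3,6),PSp_6),\]
with $V$ in its minimal embedding. Mukai \cite{Mu} proved that a general canonical curve of genus $g$ is a linear section $V\cap\p^{g-1}$, and that this section is unique up to $G$. Since $g$ general points of $V$ span such a $\p^{g-1}$, we get an $S_g$-equivariant birational equivalence
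\[\mathcal{M}_{g,g}\approx V^g/G.\]
This is the model used in \cite{Ve,FV}.

\begin{prop}\label{mukai}
Let $g\in\{7,8,9\}$, let $g=a_1+\dots+a_r$, and put $\Gamma=\prod S_{a_i}$. Then $\mathcal{M}_{g,g}/\Gamma$ is stably rational.
\end{prop}
\begin{proof}
We first check that $G\times\Gamma$ acts generically freely on $V^g$. The curve has no automorphisms, so it is enough to show that an element of $G$ fixing $g$ general points is trivial.

For $g=7$, two general subspaces of the family $V$ meet in a line. On each of the seven subspaces the other six cut out a projective frame. So the element is scalar on each subspace, and therefore on $\C^{10}$. For $g=8$, four general planes in $\C^6$ have stabilizer $PGL_2$, and a fifth plane is given by two general $2\times2$ matrices. For $g=9$, three general Lagrangian subspaces have stabilizer $SO_3$, and two more are given by two general symmetric matrices. In both cases the two matrices have trivial common stabilizer.

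Let $g=7$ or $9$. Put $F=\C(V^g)^{G\times\Gamma}$, and let $\tau$ be the generic $G$-torsor of $V^g/\Gamma$. The twist of $V$ by $\tau$ has a tautological point over an \'etale $F$-algebra of degree $g$. Hence it has a point over a field $F'$ of odd degree over $F$.

The obstruction to lifting $\tau$ to $SO_{10}$ or $Sp_6$ is a Brauer class killed by $2$. Over $F'$ its index divides $5$ or $3$, the rank of the tautological bundle. So it vanishes over $F'$, and hence over $F$. For $g=9$ this makes $\tau$ trivial, as $Sp_6$-torsors are trivial. For $g=7$ the lift is a quadratic form which is hyperbolic over $F'$. By Springer's theorem it is hyperbolic over $F$, and $\tau$ is again trivial. Therefore
\[G\times\mathcal{M}_{g,g}/\Gamma\approx V^g/\Gamma=\prod\Sym^{a_i}V.\]
Both $G$ and the right side are rational.

For $g=8$, the space $\mathcal{M}_{8,8}/\Gamma$ is birational to the quotient of $\Hom(\C^2,\C^6)^{\oplus8}$ by $(GL_2^8\rtimes\Gamma)\times GL_6$, and $Z=\C^*$. There are representations of weight $1$ of dimensions $6$ and $16$. We add $GL_2$, and then remove $GL_6$ and the groups $GL_2^{a_i}$. This leaves $PGL_2\times\Gamma$.
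\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
For $g\leq6$ apply Theorem \ref{three}. For $g=7,8,9$ apply Proposition \ref{mukai} with $\Gamma=S_g$. For $g\geq10$ the Kodaira dimension of $\Pic_{g,g}$ is non-negative by \cite{FV}.
\end{proof}

\begin{prop}\label{geight}
$P(8,3)$ has class $BPGL_2$, and $P(8,5)\times\p^6\approx P(8,3)\times\p^6$.
\end{prop}
\begin{proof}
The Poincar\'e bundle gives $P(8,3)\times\p^2\approx\mathcal{M}_{8,10}/S_{10}$. Ten general points of $C\subset\Gr(2,6)$ are planes $U_i\subset\C^6$. The relations among their Pl\"ucker vectors form a $2$-dimensional subspace of $\bigoplus\Lambda^2U_i$. This is a pencil of skew forms on $W=\bigoplus U_i^\vee\simeq\C^{20}$, for which the subspace $(\C^6)^\vee\subset W$ is isotropic.

Any eight of the points are independent. So the pencil has ten distinct degenerate members, and their kernels are the $U_i^\vee$. Hence the pencil and the isotropic subspace determine the points and the curve.

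Let $R\simeq\C^{175}$ be the space of skew forms on $\C^{20}$ with a fixed isotropic $\C^6$, and let $\Pi\subset GL_{20}$ be the stabilizer of this subspace. We have obtained a generically injective map from $\mathcal{M}_{8,10}/S_{10}$ to the set of orbits of $\Pi/\C^*$ on $\Gr(2,R)$, and the orbits in its image are free. Since $346-315=31=\dim\mathcal{M}_{8,10}$, it is birational onto $\Hom(\C^2,R)/(\Pi\times GL_2)$.

A Levi subgroup has factors $GL_6,GL_{14}$ of weight $1$ and $GL_2$ of weight $-2$. We add $GL_2$ with weight $1$ and remove these three. This proves the first statement.

Let $\mathcal{K}_\chi$ be the moduli space of triples $(S,C,L)$, with $(S,h)$ a polarized K3 surface of degree $14$, $C\in|h|$ and $\chi(L)=\chi$. The moduli space of such surfaces is birational to $\Gr(9,\Lambda^2\C^6)/PGL_6$ by \cite{Mu}. So the surfaces containing $C=V\cap\p(\Lambda)$ are parametrized by $\p(\Lambda^2\C^6/\Lambda)$. The ranks $8$ and $7$ are coprime, and $(\mathbf{F}_2)$ gives $\mathcal{K}_\chi\approx P(8,\chi)\times\p^6$.

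Let $S$ now be the geometric generic K3 surface of degree $14$. For $\chi=3,5$, the fiber of $\mathcal{K}_\chi$ over it is birational to the smooth projective moduli space $M(v_\chi)$ of sheaves with Mukai vector $v_\chi=(0,h,\chi)$. Consider
\[(0,h,5)\mapsto(8,5h,21)\mapsto(8,-3h,7)\mapsto(7,3h,8)\mapsto(3,h,0)\mapsto(0,h,3).\]
The first and fourth steps are the reflection in the $(-2)$-vector $(2,h,4)$. The second is the tensor product with $\mo(-h)$. The third and fifth are $(r,c,s)\mapsto(s,-c,r)$ and $(r,c,s)\mapsto(s,c,r)$. So a Hodge isometry of the Mukai lattice takes $v_5$ to $v_3$. By Corollary 1.3 of \cite{BM}, this implies that there is a birational map $f:M(v_5)\dashrightarrow M(v_3)$.

It remains to descend $f$ to the function field of the moduli space of K3 surfaces. The N\'eron--Severi lattice $NS$ of $M(v_\chi)$ has basis $(0,0,1),(14,\chi h,0)$, and the Galois group fixes it. So it suffices to show that a birational automorphism acting trivially on $NS$ is the identity.

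Such a map fixes an ample class, so it is biregular. It acts by $\pm1$ on the transcendental lattice $T_S$, whose rank is odd. The lattices $NS$, $T_S$ and $H^2$ have discriminants $196$, $14$ and $14$, so $H^2/(NS\oplus T_S)$ has order $14$. The sign $-1$ would force this group to be killed by $2$. Hence the action on $H^2$ is trivial. On a manifold of $K3^{[n]}$ type only the identity has this property (see \cite{HT}). Thus $\mathcal{K}_5\approx\mathcal{K}_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Statements (1) and (2) follow from Propositions \ref{gthree}, \ref{gfour}, \ref{gfiveodd}, \ref{gfiveeven} and \ref{gsix}, together with $(\mathbf{F}_3)$. In (3) we may assume $\chi\in\{1,3,5\}$, and we apply Theorem \ref{one} and Proposition \ref{geight}.
\end{proof}

Finally, Proposition \ref{mukai} gives information in the remaining degrees. The \emph{torsion order} of a unirational variety is the least positive integer which kills the degree zero part of $CH_0$ of a smooth projective model over every field extension. It divides the degree of any dominant generically finite rational map from a stably rational variety.

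\begin{coro}\label{chow}
Let $g\leq9$. Every prime factor of the torsion order of $\Pic_{d,g}$ divides $m$. In particular, if $m=1$, then smooth projective models of $\Pic_{d,g}$ have universally trivial $CH_0$.
\end{coro}
\begin{proof}
The space $\mathcal{M}_{5,5}/\Gamma$ is stably rational for every $\Gamma$ as in Proposition \ref{mukai}, by \cite{FHR}. So by Theorem \ref{two} we may assume that all the spaces $\mathcal{M}_{g,g}/\Gamma$ are stably rational.

Let $\ell$ be a prime not dividing $m$. Write $g=a_1+\dots+a_r$ with $a_1\leq\dots\leq a_r$ powers of $\ell$, each occurring fewer than $\ell$ times. Then $g!/\prod a_i!$ is prime to $\ell$. We choose an integer $n$ prime to $\ell$ with
\[(n-1)a_1\equiv\chi-1\pmod{2g-2}.\]
If $\ell$ divides $g-1$, then $a_1=1$ and we take $n=\chi$. Otherwise we take $n\equiv1\pmod\ell$ and solve the congruence modulo the part of $2g-2$ prime to $\ell$. This suffices also for $\ell=2$, since both sides are then even and $g-1$ is odd.

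The map $(C,D_1,\dots,D_r)\mapsto(C,\mo_C(nD_1+D_2+\dots+D_r))$ sends $\mathcal{M}_{g,g}/\prod S_{a_i}$ to $P(g,\chi)$. By Poincar\'e's formula its degree is $n^{2a_1}g!/\prod a_i!$, which is prime to $\ell$.
\end{proof}

\end{document}
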